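# Abbondandolo's conjecture on asymptotically linear Hamiltonian systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an asymptotically linear Hamiltonian diffeomorphism of $\mathbb R^{2n}$, non-degenerate at infinity and with non-degenerate fixed points, has either exactly one fixed point or infinitely many periodic points. If the remainder decays, or the linear map at infinity is hyperbolic, we also allow degenerate fixed points and obtain every large prime period. The analytic basis is the Merry–Uljarević maximum principle for homogeneous Hamiltonians that are not Reeb-invariant.

## 1. Introduction

Hamiltonians are smooth and 1-periodic in time. Call $H$ on $\mathbb R^{2n}$ *asymptotically quadratic* if
$$H_t=Q_t+f_t,\qquad Q_t\text{ a quadratic form},\qquad |\nabla f_t(z)|=o(|z|)\text{ uniformly in }t.$$
Let $\varphi$ and $A$ be the time-one maps of $H$ and $Q$. We always assume $\det(A-I)\neq0$. If $\varphi$ has finitely many fixed points, put
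$$N(\varphi)=\sum_{x\in\operatorname{Fix}\varphi}\dim HF^{\rm loc}(x;\mathbb F_2).$$
A non-degenerate fixed point contributes $1$ to this sum.

Such systems have a fixed point (cf. [CZ]). Abbondandolo [Ab, p. 130] conjectured that, under suitable non-degeneracy assumptions, a second fixed point forces infinitely many periodic points. This is the analogue for $\mathbb R^{2n}$ of the Hofer–Zehnder conjecture. Some non-degeneracy is necessary, since one can add homologically trivial fixed points to a linear saddle [Gü]. Gürel [Gü] states the conjecture for compactly supported $f$ and two non-degenerate fixed points. Masci [Ma] states a homological version, with hypothesis $N(\varphi)>1$.

### Previous results

A *twist point* is an isolated fixed point with non-zero local Floer homology whose mean index differs from that of $Q$.

- Abbondandolo [Ab] proved the conjecture for $n=1$.
- Gürel [Gü] treated compactly supported $f$ and a class of autonomous hyperbolic $Q$. She obtained infinitely many periodic points from a twist point, and deduced cases of the conjecture for $n\le2$.
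- Masci [Ma] obtained infinitely many periodic points from a twist point when $A$ is unitary and $f$ satisfies a decay condition.
- Li [Li] did so for every $A$ when $f$ is compactly supported. For such $f$, Li also proved the non-degenerate conjecture for $n=2$ and certain hyperbolic $A$.

For $n\geq3$ all these results require a twist point.

### New results

**Theorem A.** *Let $H$ be asymptotically quadratic with $\det(A-I)\ne0$. Suppose that the fixed points of $\varphi$ are non-degenerate and that their number $N$ is at least $2$. Then $\varphi$ has infinitely many periodic points. More precisely, for every $p$ in a set of primes of positive lower density, some point has minimal period $p^j$ with $1\le j\le N^2$.*

There is no twist condition and no further condition on $n$, $A$ or $f$. The iterates of $\varphi$ may be degenerate.

**Theorem B.** *Let $H$ be asymptotically quadratic with $\det(A-I)\neq0$. Suppose that $\operatorname{Fix}\varphi$ is finite and $N(\varphi)>1$.*

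1. *If $f_t(z)\to0$ uniformly as $|z|\to\infty$, then every sufficiently large prime is the minimal period of a point.*
2. *The same holds for arbitrary $f$ if $A$ has no eigenvalue on the unit circle.*
3. *If $A$ is unitary and $|\nabla f_t|=o(1/|z|)$, the same holds for a set of primes of density one.*

Part 1 settles the conjecture in the form stated in [Gü]. The hypothesis $N(\varphi)>1$ can be replaced by the existence of a twist point (Section 6).

Theorem A is a case of a result on Liouville manifolds, whose terminology is defined in Section 2.

**Theorem C.** *Let $M$ be a Liouville manifold with $c_1(M)=0$. Let $H,H'$ be asymptotically homogeneous with the same limit $\bar H$. Assume that $\bar H$ has no orbit of period $p^j$, for all large primes $p$ and all $j\ge0$. Suppose both time-one maps have only non-degenerate fixed points, and that their numbers of fixed points differ. Let $N$ be the larger number. Then, for every $p$ in a set of primes of positive lower density, one of the two maps has a point of minimal period $p^j$ with $1\le j\le N^2$.*

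For example, let $F$ be a Morse function on a closed orientable manifold $L$. The periodic points of $H'(q,\xi)=\xi(\nabla F(q))$ on $T^*L$ are the critical points of $F$ in the zero section. So any non-degenerate $H$ asymptotic to $H'$ with a different number of fixed points has infinitely many periodic points.

We do not prove the homological version in complete generality. It remains open when some fixed point is degenerate and none of the three hypotheses of Theorem B holds.

### Method and credits

A quadratic form is homogeneous on the symplectisation of the sphere, but it is Reeb-invariant only when its flow is unitary. Merry and Uljarević [MU] showed how to dispense with Reeb invariance. The absence of orbits at infinity bounds the length of the excursions of a Floer cylinder, and an integral maximum principle for $\log r$ then bounds their height. We prove the form of this principle that we need; related estimates appear in [AK, BCS]. We use it to transfer the Smith inequality of Seidel [Se] and Shelukhin–Zhao [SZ] to our setting, and to deform the linear map at infinity.

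For Theorem C, the Smith inequality forces the barcodes of $\varphi^{p^j}$ to stabilise, while a suitable $p$ reverses the bounded part of the Conley–Zehnder index at each step. Smith inequalities were combined with index recurrence, for Reeb flows, in [CGG]. Theorem B follows Shelukhin's scheme [Sh] of comparing long bars with a bound on boundary depth. Its new ingredient is a sublinear bound valid for every $A$.

## 2. Confinement and barcodes

Let $(M^{2n},\omega=d\lambda)$ be the completion of a Liouville domain $W$. On the end $\Sigma\times[1,\infty)$ we have $\lambda=r\alpha$, and we set $r=1$ on $W$. Write $\delta_m(x,r)=(x,mr)$ for the dilations of $S\Sigma=\Sigma\times(0,\infty)$.

Fix a compatible almost complex structure $J$ which, on the end, is dilation-invariant and satisfies $dr\circ J=-\lambda$. Let $|\cdot|$ be the associated norm. The norm $|\cdot|_0=r^{-1/2}|\cdot|$ is dilation-invariant on the end. On $\mathbb R^{2n}$ we use the standard $J$.

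Our conventions are $\iota_{X_H}\omega=-dH$, $H^{\#k}_t=kH_{kt}$, and
$$\mathcal A_H(v)=\int_0^1H_t(v)\,dt-\int v^*\lambda,\qquad \nabla\mathcal A_H(v)=J(\dot v-X_H(v)).$$
We use loops in all free homotopy classes, and $\|\cdot\|$ is the $L^2$ norm.

Call $H$ *asymptotically homogeneous* if, as $m\to\infty$, the functions $m^{-1}H_t\circ\delta_m$ converge to a smooth function $\bar H_t=rh_t(x)$ on $S\Sigma$. The convergence is required to be locally uniform, together with first space derivatives, and uniform in $t$. Then $|X_H|_0$ and $|H|/r$ are bounded.

Call such an $H$ *admissible* if $\bar H$ has no 1-periodic orbit in $S\Sigma$. An asymptotically quadratic $H$ has $\bar H=Q$, and is admissible exactly when $\det(A-I)\ne0$. An *admissible family* is a smooth family $H^\sigma$, $\sigma\in[0,1]$, of admissible Hamiltonians for which the convergence is uniform in $\sigma$ and $|\partial_\sigma H^\sigma|/r$ is bounded.

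**Lemma 2.1 (maximum principle).** *Let $u:\mathbb R\times S^1\to M$ solve $u_s+J(u_t-X_{s,t}(u))=0$, where $|X|_0\le C$. Let $r_0>1$. Suppose that the set of $s$ for which $u(s,\cdot)$ meets $\{r>r_0\}$ is bounded and has measure at most $L$. Then $r\circ u\le C'r_0$, where $C'$ depends only on $C$ and $L$.*

*Proof.* Put $\rho=\log r\circ u$. On the end the equation gives
$$\rho_s=\alpha(u_t)-\alpha(X),\qquad \rho_t=-\alpha(u_s)+d\log r(X).$$
Let $\pi$ be the projection onto the contact planes and set $F=(-\alpha(X),d\log r(X))$. Then $|F|\le C$ and
$$\Delta\rho=d\alpha(u_s,u_t)+\operatorname{div}F\ \ge\ |\pi u_s|_0^2-C|\pi u_s|_0+\operatorname{div}F\ \ge\ -C^2/4+\operatorname{div}F.$$

For $c\ge\log r_0$ let $w=(\rho-c)_+$, $a(c)=\operatorname{area}\{\rho>c\}$ and $y(c)=\int w$. The function $w$ has compact support, $a\le L$, and $\|w\|_1\le L\|\nabla w\|_1$. Testing the inequality against $w$ gives $\|\nabla w\|_2^2\le C_1\|\nabla w\|_1$. By Cauchy–Schwarz, $\|\nabla w\|_1\le C_1a$. The Sobolev embedding $W^{1,1}\subset L^2$ on the cylinder now yields
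$$y\le a^{1/2}\|w\|_2\le C_2a^{3/2}.$$
Since $y'=-a$ almost everywhere, $(y^{1/3})'\le-\frac13C_2^{-2/3}$ as long as $y>0$. Hence $y(c)=0$ for $c\ge\log r_0+3C_2\sqrt L$. ∎

**Lemma 2.2.** *Let $H^\sigma$ be an admissible family, with action functionals $\mathcal A_\sigma$.*

(a) *There is $C$ such that $\max r(v)\le C(1+\|\nabla\mathcal A_\sigma(v)\|^2)$ for all loops $v$ and all $\sigma$.*

(b) *Suppose $|\int\partial_\sigma H^\sigma_t(x)\,dt|<\Lambda$ for every $\sigma$ and every 1-periodic orbit $x$ of $H^\sigma$. Then there is $C$ such that, for all $v$ and $\sigma$,*
$$\Big|\int\partial_\sigma H_t^\sigma(v)\,dt\Big|\le\Lambda+C\|\nabla\mathcal A_\sigma(v)\|^2.$$

*Proof.* (a) Otherwise there are $\sigma_\nu\to\sigma$ and loops $v_\nu$ with $m_\nu=\max r(v_\nu)\to\infty$ and $\|\nabla\mathcal A_{\sigma_\nu}(v_\nu)\|^2=o(m_\nu)$. Let $C_0$ bound $|X_{H^\sigma}|_0$ for all $\sigma$.

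On the part of $v_\nu$ where $r\ge e^{-C_0-1}m_\nu$, we have $\int|\dot v_\nu-X|_0^2\to0$. So $\log r$ varies there by at most $C_0+o(1)$, and this part is the whole loop for large $\nu$. The loops $\delta_{m_\nu}^{-1}v_\nu$ therefore lie in a compact subset of $S\Sigma$. They solve Hamilton's equation for $\bar H^\sigma$ up to an error tending to zero in $L^2$. A subsequence converges uniformly, and hence in $W^{1,2}$, to a 1-periodic orbit. This contradicts admissibility.

(b) By (a) and Arzelà–Ascoli, there is $\eta>0$ such that the left side is less than $\Lambda$ whenever $\|\nabla\mathcal A_\sigma(v)\|\le\eta$. For the other loops, use (a) and the bound on $|\partial_\sigma H^\sigma|/r$. ∎

By (a), every loop meeting $\{r>r_0\}$ has $\|\nabla\mathcal A_\sigma\|\ge1$ once $r_0$ is large. Lemma 2.1, with $L=E$, then confines all Floer cylinders of energy at most $E$ to one compact set. Exactness excludes bubbling.

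The usual construction therefore gives a filtered Floer complex over any field for an admissible $H$. Non-degeneracy and regularity are achieved by small compactly supported perturbations of the Hamiltonian [FHS], which preserve the estimates above. We write $HF^I(H)$ for the homology in an action window $I$. We write $\beta(H)$ for the *boundary depth* [Us], the length of the longest finite bar, or $0$ if there is none.

**Proposition 2.3.** *For an admissible family, $HF(H^0)\cong HF(H^1)$. If $|\int\partial_\sigma H_t^\sigma(x)\,dt|\le\Lambda$ on all 1-periodic orbits of all $H^\sigma$, then $|\beta(H^0)-\beta(H^1)|\le2\Lambda$.*

*Proof.* Some such $\Lambda$ exists by Lemma 2.2(a). Fix $\Lambda'>\Lambda$ and take $C$ from Lemma 2.2(b). Use continuation along paths $\sigma(s)$ with $|\sigma'|\le1/(2C)$. Solutions satisfy
$$\frac d{ds}\mathcal A_{\sigma(s)}(u(s,\cdot))\le-\tfrac12\|u_s\|^2+\Lambda'|\sigma'|.$$
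Their energy is therefore bounded, and they are confined as above. The continuation maps in both directions raise action by at most $\Lambda'$. The homotopies from their compositions to the identity use paths of total variation at most $2$, so they raise action by at most $2\Lambda'$. Thus the persistence modules are $\Lambda'$-interleaved. ∎

In particular, for admissible $H,H'$ with bounded difference,
$$|\beta(H)-\beta(H')|\le2\int_0^1\sup|H_t-H'_t|\,dt.\tag{2.1}$$
This defines $\beta$ for degenerate $H$ by continuity, and Proposition 2.3 remains valid. Reparametrising time does not change $\beta$, since one can then take $\Lambda=0$. For admissible asymptotically quadratic $H$, we get $\dim HF(H)=\dim HF(Q)=1$.

## 3. The Smith inequality

We use the following theorem of Shelukhin and Zhao [SZ, Theorem C]. Let $K$ be a Hamiltonian on a Liouville domain which is constant near the boundary, and let $p$ be a prime. If the endpoints of $pI$ are not actions of $K^{\#p}$, then
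$$\dim HF^I(K;\mathbb F_p)\le\dim HF^{pI}(K^{\#p};\mathbb F_p).\tag{3.1}$$

**Proposition 3.1.** *For bounded $I$, inequality (3.1) also holds for every asymptotically homogeneous $H$ such that $H^{\#p}$ is admissible.*

*Proof.* We cut $H$ off so that all new orbits have very large action in absolute value.

*Step 1: a model cutoff.* Let $C_0$ bound $|d\log r(X_{\bar H})|$ and put $D=3e^{pC_0}$. Choose $\eta,\chi:(0,\infty)\to[0,1]$ with

- $\eta=0$ on $(0,1]$ and $\eta=1$ on $[2,\infty)$;
- $\chi=1$ on $(0,D]$ and $\chi=0$ on $[2D,\infty)$.

We claim that for a suitable constant $c$, the Hamiltonian $K=\chi(r)\bar H+c\eta(r)$ on $S\Sigma$ has no $p$-periodic orbit of action zero.

Since $|d\log r(X_K)|\le C_0$, each $p$-periodic orbit lies in $\{r<D\}$ or in $\{r>2\}$. An orbit in $\{r<D\}$ must meet $\{1\le r\le2\}$, since $\bar H$ has no $p$-periodic orbit. If such orbits existed for arbitrarily small $c$, a subsequence would converge to an orbit of $\bar H$. So for small $c$ there are none.

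An orbit in $\{r>2\}$ is an orbit of $\chi\bar H$, with action shifted by $pc$. Action spectra have measure zero (cf. [HZ]), so almost every small $c$ proves the claim. By iteration, $K$ has no 1-periodic orbit of action zero either.

*Step 2: a uniform estimate.* On $W_R=\{r\le3DR\}$ put
$$K_R=\chi(r/R)H+Rc\,\eta(r/R).$$
This equals $H$ on $\{r\le R\}$ and is constant near $\partial W_R$. Moreover, $|X_{K_R}|_0$ is bounded independently of $R$.

Fix $a$ with $I\cup pI\subset[-a,a]$, and let $k\in\{1,p\}$. We claim there is $r_0$ such that, for $R\ge r_0$, every loop $v$ in $W_R$ meeting $\{r\ge r_0\}$ satisfies
$$\|\nabla\mathcal A_{K_R^{\#k}}(v)\|>2\quad\text{or}\quad|\mathcal A_{K_R^{\#k}}(v)|>a+1.\tag{3.2}$$

Otherwise there are $R_\nu\to\infty$ and loops $v_\nu$ of bounded gradient and action with $m_\nu=\max r(v_\nu)\to\infty$. We may assume $R_\nu/m_\nu\to\tau\in[1/(3D),\infty]$. Then $m_\nu^{-1}K_{R_\nu}\circ\delta_{m_\nu}$ converges with its first space derivatives to $\tau K\circ\delta_{1/\tau}$, or to $\bar H$ if $\tau=\infty$. As in Lemma 2.2, a subsequence of the rescaled loops converges in $W^{1,2}$ to a $k$-periodic orbit of the limit. Its action is $\lim\mathcal A(v_\nu)/m_\nu=0$. This contradicts Step 1 or admissibility.

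*Step 3: comparison.* By (3.2), the orbits of $K_R^{\#k}$ with action in $kI$ lie in $\{r<r_0\}$. A Floer cylinder joining two of them has energy at most $2a$, and each of its loops has action in $[-a,a]$. By (3.2) and Lemma 2.1, it lies in $\{r\le r_1\}$ with $r_1$ independent of $R$. These statements persist under the small perturbations used to define Floer homology.

After increasing $r_1$, the same confinement holds for $H^{\#k}$. For $R>r_1$, choose the perturbations of $H^{\#k}$ and $K_R^{\#k}$ to agree near $\{r\le r_1\}$. Their complexes in the window $kI$ then coincide. Apply (3.1) to $K_R$. ∎

## 4. Proof of Theorems A and C

Trivialise the canonical bundle of $M$. This gives a $\mathbb Z$-grading $\mu$ compatible with iteration. We use the standard iteration formula [Lo]. For a non-degenerate 1-periodic orbit $x$ with mean index $\Delta(x)$, there are at most $n$ numbers $\theta_l\in\mathbb R\setminus\mathbb Z$ such that
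$$\mu(x^k)=k\Delta(x)+e_x(k),\qquad e_x(k)=\sum_l\big(1-2\{k\theta_l\}\big),\tag{4.1}$$
whenever $x^k$ is non-degenerate. Here $\{\cdot\}$ is the fractional part. The function $1-2\{\theta\}$ is odd and continuous on $\mathbb R\setminus\mathbb Z$.

**Lemma 4.1.** *Let $\Theta\subset\mathbb R$ be finite, $m\in\mathbb N$ and $\eta>0$. The primes $p$ satisfying*
$$\operatorname{dist}\big(p^j\theta-(-1)^j\theta,\ \mathbb Z\big)<\eta\qquad(\theta\in\Theta,\ 0\le j\le m)$$
*have positive lower density among all primes.*

*Proof.* Choose $D\in\mathbb N$ and $\gamma_1,\dots,\gamma_b$ such that $1,\gamma_1,\dots,\gamma_b$ are rationally independent and $\Theta\subset\frac1D\mathbb Z+\sum_i\mathbb Z\gamma_i$.

By the theorem of Vinogradov and Rhin [Rh], a real polynomial with an irrational non-constant coefficient is equidistributed modulo $1$ along the primes. Apply this to $ap/D+\sum_{i,j}n_{ij}\gamma_ip^j$, where $a\in\mathbb Z$, $1\le j\le m$, and the integers $n_{ij}$ are not all zero. Weyl's criterion and the prime number theorem in progressions show that the vectors $(p^j\gamma_i)_{i,j}$ are equidistributed in the torus along the primes $p\equiv-1\pmod D$. Take those $p$ for which this vector is close to $((-1)^j\gamma_i)_{i,j}$. ∎

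*Proof of Theorem C.* Put $m=N^2$. By Lemma 4.1, a set of odd primes $p$ of positive lower density satisfies the following conditions for both $H$ and $H'$.

(i) For $0\le j\le m$, the $p^j$-th iterate of the Hamiltonian is admissible, and the $p^j$-th iterate of each 1-periodic orbit is non-degenerate.

(ii) Every non-zero sum $\sum_x\epsilon_x\Delta(x)$ over the 1-periodic orbits, with $\epsilon_x\in\{0,\pm1\}$, exceeds $(n+1)N/p$ in absolute value.

(iii) $|e_x(p^j)+e_x(p^{j+1})|<1/N$ for every 1-periodic orbit $x$ and $0\le j<m$.

Indeed, (i) and (ii) hold for all large primes, and (iii) follows from the lemma.

Let $x_1,\dots,x_q$ be the 1-periodic orbits of $H$, and let $\varphi$ be its time-one map. We prove:
$$\text{if }\operatorname{Fix}\varphi^{p^m}=\operatorname{Fix}\varphi,\text{ then }\dim HF(H^{\#p^m};\mathbb F_p)=q.\tag{4.2}$$
The same statement holds for $H'$. The two Floer homologies are isomorphic by Proposition 2.3, while the numbers of fixed points differ. So (4.2) implies the theorem.

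Add to $H$ a small compactly supported function which is constant near the graph of each $x_i$, so that the actions become distinct. The orbits $x_i$ and their linearisations do not change. By Lemma 2.2(a) and non-degeneracy, no new $p^m$-periodic orbit appears. Number the orbits by increasing action.

For $k=p^j$ with $j\le m$, the complex of $H^{\#k}$ over $\mathbb F_p$ has generators $x_1^k,\dots,x_q^k$, in this order of action. Its barcode normal form [Ba] is a collection $\mathcal P_j$ of disjoint pairs $(i,i')$ with $i<i'$ and
$$\mu(x_{i'}^k)-\mu(x_i^k)=1.\tag{4.3}$$
For an interval $I\subset\{1,\dots,q\}$, let $n_j(I)$ be the number of pairs contained in $I$. The homology in the corresponding action window has dimension $|I|-2n_j(I)$. Proposition 3.1 therefore gives
$$n_{j+1}(I)\le n_j(I).$$
Consequently the integers
$$s_j=\sum_{i=1}^q\big(n_j([1,i])+n_j([i,q])\big)\in[0,N^2]$$
are non-increasing in $j$.

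Suppose $s_j=s_{j+1}>0$. Then each summand is unchanged. The numbers $n_j([1,i])$ determine which indices are upper ends of pairs, and the numbers $n_j([i,q])$ determine which are lower ends. So $\mathcal P_j$ and $\mathcal P_{j+1}$ have the same upper ends, the same lower ends, and the same number $\nu\ge1$ of pairs.

Let $\epsilon_i$ be $1$ at upper ends, $-1$ at lower ends, and $0$ elsewhere. Summing (4.3) over the pairs and using (4.1) gives
$$k\sum_i\epsilon_i\Delta(x_i)+\sum_i\epsilon_ie_{x_i}(k)=\nu\qquad\text{for }k=p^j\text{ and }k=p^{j+1}.$$
Since $|e_x|\le n$, the equation for $k=p^{j+1}$ and (ii) force $\sum_i\epsilon_i\Delta(x_i)=0$. Adding the two equations and using (iii) now gives $2\nu<1$, a contradiction.

Thus $s_j$ decreases strictly until it vanishes. Hence $\mathcal P_m$ is empty, which proves (4.2). ∎

*Proof of Theorem A.* Take $H'=Q$. For large $p$, no power $A^{p^j}$ has eigenvalue $1$, so its only fixed point is the origin. The periodic points given by Theorem C therefore belong to $\varphi$. ∎

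## 5. Sublinear growth of the boundary depth

From now on the coefficient field is $\mathbb F_2$.

**Proposition 5.1.** *If $H=Q+f$ with $f$ compactly supported, then $\beta(H^{\#k})=o(k)$ as $k\to\infty$ through integers with $\det(A^k-I)\neq0$.*

### 5.1. Words

Reparametrise time so that $H_t$ vanishes near integer $t$. A *word* is a composition of letters, each of which is $\varphi$, $A$, or the time-$\sigma$ map of an autonomous Hamiltonian $K$. We generate it by concatenating the Hamiltonians, and we write $\beta(\text{word})$ when the result is admissible. Section 2 gives two rules.

**(W1)** Replacing one letter $\varphi$ by $A$ changes $\beta$ by at most $2\max|f|$.

**(W2)** Let $\sigma$ run over $[0,1]$ in one letter. Suppose the word stays admissible and $|K|\le\Lambda$ at that letter on all periodic orbits. Then $\beta$ changes by at most $2\Lambda$.

### 5.2. Normal form and rescaling

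We use the normal form of a symplectic matrix [BC], written as follows. The space $\mathbb R^{2n}$ is a symplectic direct sum of an $A$-invariant hyperbolic subspace and of $A$-invariant *blocks*. A block of size $d$ is the space of real or complex polynomials of degree less than $d$, with
$$(AP)(\tau)=\zeta P(\tau+1),\qquad \omega(P_1,P_2)=\operatorname{Re}\Big(c\sum_{a+b=d-1}(-1)^aP_1^{(a)}(0)\overline{P_2^{(b)}(0)}\Big).$$
Here $|\zeta|=1$, with $c=\pm1$ for even $d$ and $c=\pm i$ for odd $d$. Real polynomials occur only when $\zeta$ is real and $d$ is even.

Define a symplectic map $D_k$ by $(D_kP)(\tau)=k^{-(d-1)/2}P(k\tau)$ on each block, and as the identity on the hyperbolic subspace.

Fix $\varepsilon\in(0,1/10)$, let $k$ be large, and put $\ell=\lceil\varepsilon k\rceil$. For $2\ell\le k'\le k$ set
$$\psi_{k'}=A^\ell\varphi^{k'-2\ell}A^\ell.$$
Choose a ball $B$ containing both ends of each unit-time trajectory of $Q+\sigma f$, $\sigma\in[0,1]$, that meets $\operatorname{supp}f$. Call a pair of points $(z,\hat z)$

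- *free* if $\hat z=A^{k'}z$;
- *scattered* if $A^az\in B$ and $A^{-b}\hat z\in B$ for some integers $a,b\in[\ell,k]$.

If the trajectory from $z$ meets $\operatorname{supp}f$ during a letter $\varphi$, then $(z,\psi_{k'}z)$ is scattered, as one sees from the first and last such letter. Otherwise this pair is free. The same holds with $\sigma f$ in place of $f$.

Let $(z,\hat z)$ be scattered, and let $P,\hat P$ be the components of $D_kz,D_k\hat z$ in a block of size $d$. The map $D_k$ multiplies $j$-th derivatives by $k^{j-(d-1)/2}$. So there are $\tau_+,\tau_-\in[\varepsilon,1]$ with
$$|P^{(j)}(\tau_+)|\le C_0,\qquad|\hat P^{(j)}(-\tau_-)|\le C_0\qquad\text{for }0\le j\le\tfrac{d-1}2,\tag{5.1}$$
where $C_0$ depends only on $A$ and $B$.

### 5.3. Case 1: some block has odd size $d=2m+1$

We use a displacement argument in the spirit of [Us]. Work in this block and write $\psi=\psi_k$.

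Suppose that (5.1) holds and $P-\hat P$ is a constant $c$. Then $P'=\hat P'$ has degree less than $2m$, and its derivatives of order less than $m$ are bounded at two points of $[-1,1]$ at distance at least $2\varepsilon$. Hermite interpolation bounds $P'$. The case $j=0$ of (5.1) then gives, in a fixed norm on the block,
$$\|\hat P\|\le C_1,\qquad|c|\le C_1,\tag{5.2}$$
with $C_1$ independent of $k$.

Let $w$ be the vector of the block for which $D_kw$ is the constant $C_1+1$. Let $L$ be the linear Hamiltonian with $X_L=w$. Since $D_k$ is symplectic, $|L(\hat z)|\le C_2$ whenever $\|\hat P\|\le C_1$, with $C_2$ independent of $k$.

Choose a smooth function $\kappa$ with bounded derivative, $|\kappa|\le C_2+1$, and $\kappa(x)=x$ for $|x|\le C_2$. The time-one map of $\kappa\circ L$ is
$$g(z)=z+\kappa'(L(z))\,w.$$

If $z$ is a fixed point of $g\psi$, then $(z,\psi z)$ is not scattered. Indeed, otherwise (5.2) applies with $c=\kappa'(L(\psi z))(C_1+1)$. Its first inequality gives $c=C_1+1$, contradicting its second.

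This remains true for all $\sigma f$. So no periodic orbit meets the support of the deformation from $f$ to $0$, and Proposition 2.3 gives $\beta(g\psi)=\beta(gA^k)$. Since $\beta(A^k)=0$, (2.1) and (W1) yield
$$\beta(\varphi^k)\le4\ell\max|f|+4(C_2+1).\tag{5.3}$$
Divide by $k$, let $k\to\infty$, and then let $\varepsilon\to0$. This proves Case 1.

### 5.4. Case 2: every block has even size

This includes the case in which there are no blocks. We compare $\varphi^k$ with a product of three iterates of length about $k/3$.

*Step 1: a monotone quadratic form.* On a block of size $2m$ put
$$G(P)=\operatorname{Re}\sum_{a=0}^{m-1}(-1)^{m-1-a}P^{(a)}(0)\overline{P^{(2m-1-a)}(0)}.$$
Differentiation gives a telescoping sum, so
$$G(P(\cdot+\tau))-G(P)=\int_0^\tau|P^{(m)}|^2.\tag{5.4}$$
In particular $G(AP)\ge G(P)$, with equality only if $\deg P<m$.

Let $T_\sigma$ multiply $P^{(a)}(0)$ by $e^\sigma$ for $a<m$ and by $e^{-\sigma}$ for $a\ge m$, in every block. Let it be the identity on the hyperbolic subspace. This is the Hamiltonian flow of a sum $\sum_{\text{blocks}}\pm G$. It preserves each $G$ and commutes with $D_k$. Write $T=T_1$.

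Consider a word in $\varphi$ and letters $T_\sigma$, $\sigma\in[0,1]$, containing at least one $\varphi$. It is admissible if some $\sigma$ is positive. To see this, take a periodic orbit of its linear part. Each $G$ is constant along it, so each block component has degree less than $m$. The modulus of its leading coefficient is multiplied by $e^{\sum\sigma}>1$ in one period, so the component vanishes. The hyperbolic component also vanishes.

On a periodic orbit of any admissible word of this kind, $|G|\le\max_B|G|$ between letters. Indeed, if the orbit misses $\operatorname{supp}f$, it is zero. Otherwise each point between letters is preceded and followed by a point of $B$, with $G$ non-decreasing in between.

Put $b(k)=\beta(T\varphi^k)$. Write $k=k_1+k_2+k_3$ with $|k_i-k/3|<1$. By (W1) and (W2), there is $C$ independent of $k$ such that
$$b(k)\le2k\max|f|,\qquad\big|b(k)-\beta(T\varphi^{k_3}T\varphi^{k_2}T\varphi^{k_1})\big|\le C.\tag{5.5}$$
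Likewise $|b(k)-\beta(\varphi^k)|\le C$ when $\det(A^k-I)\ne0$. It therefore suffices to show that $b(k)=o(k)$.

*Step 2: an a priori bound.* Let $R_\sigma\in SO(3)$ be the one-parameter group of rotations through $2\pi\sigma/3$ about $(1,1,1)$. Let it act unitarily on $(\mathbb R^{2n})^3=\mathbb R^3\otimes\mathbb R^{2n}$, so that $R_1(z_1,z_2,z_3)=(z_3,z_1,z_2)$.

**Claim.** *Suppose each pair $(z_i,\hat z_i)$, $i=1,2,3$, is scattered or is free with $k'=k_i$, and that*
$$(z_1,z_2,z_3)=R_\sigma(T\hat z_1,T\hat z_2,T\hat z_3).\tag{5.6}$$
*Then $|D_kz_i|\le C_\varepsilon$, independently of $k$ and $\sigma$.*

On the unstable subspace choose a Euclidean norm in which $A^{-1}$ contracts by a factor $q<1$. For both types of pair, $|z_i^u|\le q|\hat z_i^u|+C$. By (5.6), $\sum|z_i^u|^2=\sum|\hat z_i^u|^2$. This bounds the unstable components. The stable components are bounded in the same way, with $z$ and $\hat z$ exchanged.

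Suppose the components $P_i,\hat P_i$ of $D_kz_i,D_k\hat z_i$ in a block of size $2m$ are unbounded along a sequence. Pass to a subsequence on which the type of each pair is fixed, divide by the total norm, and take a limit. We obtain polynomials $P_i,\hat P_i$, not all zero, that satisfy (5.6). There are two possibilities for each $i$.

- If the pair is scattered, (5.1) shows that $P_i$ vanishes to order $m$ at some $\tau_+\ge\varepsilon$, and $\hat P_i$ vanishes to order $m$ at some $-\tau_-\le-\varepsilon$. By (5.4),
$$G(\hat P_i)-G(P_i)=\int_{-\tau_-}^0|\hat P_i^{(m)}|^2+\int_0^{\tau_+}|P_i^{(m)}|^2\ge0.$$
Equality forces $P_i=\hat P_i=0$.
- If the pair is free, then $\hat P_i=\zeta_iP_i(\cdot+\tau_i)$ with $|\zeta_i|=1$ and $\tau_i\ge1/4$. So $G(\hat P_i)\ge G(P_i)$, and equality forces $\deg P_i<m$.

By (5.6), $\sum G(P_i)=\sum G(\hat P_i)$, so equality holds for every $i$. Let $j<m$ be the largest degree that occurs. Let $\mathbf c,\hat{\mathbf c}$ be the vectors of degree-$j$ coefficients of $(P_i)$ and $(\hat P_i)$. The two possibilities give $|\mathbf c|=|\hat{\mathbf c}|\neq0$. But (5.6) gives $\mathbf c=e\,R_\sigma\hat{\mathbf c}$. This contradiction proves the claim.

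*Step 3: rotating the three factors.* On $\mathbb R^{6n}$ consider
$$\Psi_\sigma=R_\sigma\circ(T\psi_{k_1}\times T\psi_{k_2}\times T\psi_{k_3}).$$
Its concatenated Hamiltonian is asymptotically quadratic. By the claim with three free pairs, the fixed space of its linear part is bounded, hence zero. So the family is admissible.

The Hamiltonian generating $R_\sigma$ is a fixed linear combination of the functions $\omega(z_i,z_j)=\omega(D_kz_i,D_kz_j)$. By the claim it is bounded at fixed points, independently of $k$. Proposition 2.3 gives
$$|\beta(\Psi_1)-\beta(\Psi_0)|\le C_\varepsilon.\tag{5.7}$$

With split perturbations, the complex of $\Psi_0$ is the tensor product of the complexes of its factors. The tensor product of two bars consists of bars no longer than the shorter one. Hence
$$\beta(\Psi_0)\le\max_i\beta(T\psi_{k_i}).\tag{5.8}$$

We also have
$$\beta(\Psi_1)=\beta(T\psi_{k_3}T\psi_{k_2}T\psi_{k_1}).\tag{5.9}$$
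To see this, let $F$ be a 3-periodic Hamiltonian that generates $T\psi_{k_i}$ during the first half of $[i-1,i]$ and vanishes during the second half. Let $R(t)$ be the identity on $[0,\frac12]$ and then run from $R_0$ to $R_1$, becoming constant near $t=1$. The map
$$v\longmapsto\big(t\mapsto R(t)(v(t),v(t+1),v(t+2))\big)$$
is a linear $L^2$-isometry from 3-periodic loops in $\mathbb R^{2n}$ onto 1-periodic loops in $\mathbb R^{6n}$. It identifies the action functional of $F$ with that of $\Psi_1$, because $\lambda(X_K)=K$ for quadratic $K$ and the radial Liouville form $\lambda$. It therefore identifies their Floer equations. This remains so after a small perturbation of $F$ and the corresponding bounded perturbation on $\mathbb R^{6n}$, which proves (5.9).

*Step 4: conclusion.* Combining (5.5), (5.7)–(5.9) and (W1), we get
$$b(k)\le\max_ib(k_i)+C\varepsilon k+C_\varepsilon,$$
with $C$ independent of $\varepsilon$ and $k$. The number $\gamma=\limsup b(k)/k$ is finite by (5.5), and it satisfies $\gamma\le\gamma/3+C\varepsilon$ for every small $\varepsilon$. Hence $\gamma=0$. This completes the proof of Proposition 5.1. ∎

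## 6. Proof of Theorem B

**The lower bound.** We use two facts about Hamiltonians with finitely many 1-periodic orbits.

- The barcode has $N(\varphi)$ finite endpoints, and they all lie in the action spectrum. This holds because the homology of a narrow window around an action value is the sum of the local homologies at that value; see [Sh].
- The dimension of local Floer homology is unchanged under $k$-fold iteration, provided no eigenvalue other than $1$ of the linearised map is a $k$-th root of unity [GG].

Let $p$ be a large prime that is not a minimal period. Then $\operatorname{Fix}\varphi^p=\operatorname{Fix}\varphi$ and
$$N(\varphi^p)=N(\varphi)>1=\dim HF(H^{\#p}).$$
So there is a finite bar, and its endpoints are $p$ times actions of $H$. Therefore
$$\beta(H^{\#p})\ge p\delta,\tag{6.1}$$
where $\delta$ is the least positive difference of actions of $H$. We show that (6.1) fails for the primes asserted.

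**Part 1.** Approximate $f$ uniformly by compactly supported functions. By (2.1) and Proposition 5.1, $\beta(H^{\#p})=o(p)$.

For the other two parts, fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $R\ge1$ choose a point $z_R$ with $|z_R|=R$, and put
$$f_{R,t}(z)=f_t(z_R)+\chi(|z|/R)\big(f_t(z)-f_t(z_R)\big).$$
This equals $f$ on $\{|z|\le R\}$, and it is compactly supported up to a function of $t$. Let $\varphi_{R,\sigma}$ be the time-one map of $Q+(1-\sigma)f+\sigma f_R$.

**Part 2.** The gradients of these remainders are $o(|z|)$ uniformly in $R$ and $\sigma$. So for each $\eta>0$ there is $C_\eta$ with
$$|\varphi_{R,\sigma}(z)-Az|\le\eta|z|+C_\eta.$$
By hyperbolicity, every periodic sequence satisfies $\sup_j|z_j|\le C_A\sup_j|z_{j+1}-Az_j|$. Taking $\eta<1/C_A$, we see that all periodic orbits of all periods lie in a ball independent of $R$ and $\sigma$. Fix $R$ larger than its radius. Propositions 2.3 and 5.1 give
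$$\beta(H^{\#p})=\beta((Q+f_R)^{\#p})=o(p).$$

**Part 3.** Now $|\varphi_{R,\sigma}(z)-Az|=o(1/|z|)$ uniformly in $R$ and $\sigma$. Since $A$ is unitary, one step changes $|z|^2$ by $o(1)$ as $|z|\to\infty$.

Fix $\Gamma$ and consider primes with $\|(A^p-I)^{-1}\|\le\Gamma$. We claim that all $p$-periodic points have norm $o(\sqrt p)$, uniformly in $R$ and $\sigma$. Suppose instead that $|z|\ge c\sqrt p$ for a fixed $c>0$ and arbitrarily large $p$. Then all iterates of $z$ have norm at least $|z|/2$, and so
$$|z|\le\Gamma|A^pz-z|\le o(p)/|z|,$$
a contradiction.

Take $R=\eta\sqrt p$ for a fixed $\eta>0$. For large $p$, the claim and Proposition 2.3 give $\beta(H^{\#p})=\beta((Q+f_R)^{\#p})$.

All blocks of $A$ have size $1$. In that case Section 5.3 needs no interpolation and applies with $\ell=0$. The ball $B$ has radius $O(R)$, so $C_1=O(R)$ and $C_2=O(R^2)$. By (5.3), $\beta(H^{\#p})\le C\eta^2p$ for large $p$, with $C$ independent of $\eta$.

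Thus only finitely many primes with $\|(A^p-I)^{-1}\|\le\Gamma$ satisfy (6.1). By equidistribution of $p\theta$ for irrational $\theta$, the upper density of the remaining primes tends to $0$ as $\Gamma\to\infty$. ∎

**Twist points.** Suppose that $\operatorname{Fix}\varphi$ is finite and contains a twist point $x$. If $N(\varphi)>1$, Theorem B applies. If $N(\varphi)=1$ and a large prime $p$ is not a minimal period, then $HF(H^{\#p})\cong HF^{\rm loc}(x^p)$. Its degree is within $n$ of both $p\Delta(x)$ and $p\Delta(Q)$, which is impossible for large $p$. So the conclusions of Theorem B hold in this case too.

## References

[Ab] A. Abbondandolo, *Morse Theory for Hamiltonian Systems*, Chapman & Hall/CRC, 2001.

[AK] A. Abbondandolo, J. Kang, Symplectic homology of convex domains and Clarke's duality, *Duke Math. J.* 171 (2022).

[Ba] S. Barannikov, The framed Morse complex and its invariants, *Adv. Soviet Math.* 21 (1994).

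[BC] N. Burgoyne, R. Cushman, Conjugacy classes in linear groups, *J. Algebra* 44 (1977).

[BCS] F. Broćić, D. Cant, E. Shelukhin, The chord conjecture for conormal bundles, preprint, 2024.

[CGG] E. Çineli, V. Ginzburg, B. Gürel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, preprint, 2024.

[CZ] C. Conley, E. Zehnder, Morse-type index theory for flows and periodic solutions for Hamiltonian equations, *Comm. Pure Appl. Math.* 37 (1984).

[FHS] A. Floer, H. Hofer, D. Salamon, Transversality in elliptic Morse theory for the symplectic action, *Duke Math. J.* 80 (1995).

[GG] V. Ginzburg, B. Gürel, Local Floer homology and the action gap, *J. Symplectic Geom.* 8 (2010).

[Gü] B. Gürel, Periodic orbits of Hamiltonian systems linear and hyperbolic at infinity, *Pacific J. Math.* 271 (2014); arXiv:1209.3529.

[HZ] H. Hofer, E. Zehnder, *Symplectic Invariants and Hamiltonian Dynamics*, Birkhäuser, 1994.

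[Li] M. Li, Periodic points of Hamiltonian diffeomorphisms equal to nondegenerate linear maps at infinity, arXiv:2510.27193.

[Lo] Y. Long, *Index Theory for Symplectic Paths with Applications*, Birkhäuser, 2002.

[Ma] L. Masci, A Poincaré–Birkhoff theorem for asymptotically unitary Hamiltonian diffeomorphisms, arXiv:2403.01855.

[MU] W. Merry, I. Uljarević, Maximum principles in symplectic homology, *Israel J. Math.* 229 (2019).

[Rh] G. Rhin, Sur la répartition modulo 1 des suites $f(p)$, *Acta Arith.* 23 (1973).

[Se] P. Seidel, The equivariant pair-of-pants product in fixed point Floer cohomology, *Geom. Funct. Anal.* 25 (2015).

[Sh] E. Shelukhin, On the Hofer–Zehnder conjecture, *Ann. of Math.* 195 (2022).

[SZ] E. Shelukhin, J. Zhao, The $\mathbb Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology, *J. Symplectic Geom.* 19 (2021); arXiv:1905.03666.

[Us] M. Usher, Boundary depth in Floer theory and its applications to Hamiltonian dynamics and coisotropic submanifolds, *Israel J. Math.* 184 (2011).
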